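\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{xcolor}
\usepackage[breaklinks,colorlinks,citecolor=teal,linkcolor=teal,urlcolor=teal]{hyperref}

\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\theoremstyle{plain}
\newtheorem{intro-theorem}[intro]{Theorem}
\newtheorem{intro-corollary}[intro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{{\mathbf Q}}
\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\P{{\mathbf P}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
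\def\fq{\mathfrak{q}}
\def\de{\partial}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\lcdef}{lcdef}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Sublinear bounds for local cohomological dimension]{Sublinear Bounds for Local Cohomological Dimension via Hodge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be a non-zero proper ideal in an $N$-dimensional regular local ring $S$ containing $\Q$. We prove that if $S/I$ has projective dimension $p$ and the minimal primes of $I$ have height at most $r$, then $I$ has cohomological dimension at most $2(pN)^{1-1/r}$. This is a characteristic zero substitute for the vanishing theorem of Peskine and Szpiro. It follows from a vanishing theorem for the Hodge filtration on local cohomology, whose optimal form we determine for $r=2$.

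As applications, we obtain Barth--Lefschetz and dual Kodaira--Akizuki--Nakano theorems for Cohen--Macaulay varieties of small codimension with arbitrary singularities.
\end{abstract}

\maketitle

\section{Introduction}
The vanishing theorem of Peskine and Szpiro \cite[Ch.~III, \S4]{PS} bounds local cohomology by the length of a free resolution. For an ideal $I$ in a regular local ring $S$, write
\[ \cd(S,I)=\max\{j\mid H^j_I(S)\neq 0\}. \]
The theorem says that, in positive characteristic,
\[ \cd(S,I)\leq \pd_S(S/I). \]
In particular, if $S/I$ is Cohen--Macaulay, then $H^j_I(S)$ is non-zero for only one value of $j$. Such an ideal is called a \emph{cohomologically complete intersection} (CCI) \cite{HS}.

In characteristic zero, the inequality survives when $S/I$ has depth at most three, at least for $S$ essentially of finite type over a field \cite{Ogus,Varbaro,DT}. In general, however, no function of the projective dimension bounds $\cd(S,I)$. The maximal minors of a generic $(n+1)\times n$ matrix give projective dimension $2$ and cohomological dimension $n+1$ \cite{BS}. A general bound must therefore involve $N=\dim S$. If the minimal primes of $I$ have height at most $r$, Faltings \cite{Faltings} proved
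\[ \cd(S,I)\leq N-\left\lfloor \frac{N-1}{r}\right\rfloor, \]
and this is sharp for arbitrary ideals \cite{Lyu85}. It has been refined for prime ideals, for normal quotients and under Serre's conditions \cite{HL,DT}. To our knowledge, all bounds in the literature that apply to every Cohen--Macaulay quotient of a given codimension are linear in $N$.

In this paper, we show that a bound on the projective dimension saves a power of $N$.

\begin{intro-theorem}\label{thm-Main}
Let $S$ be a regular local ring of dimension $N$ containing $\Q$, and let $I$ be a non-zero proper ideal. Assume that $\pd_S(S/I)\leq p$ and that every minimal prime of $I$ has height at most $r$. Then
\[ \cd(S,I)\leq 2\,(pN)^{1-1/r}. \]
In particular, if $S/I$ is Cohen--Macaulay of codimension $r$, then $\cd(S,I)\leq 2(rN)^{1-1/r}$.
\end{intro-theorem}

\begin{rmk}
One can always take $r=p$. The bound is less than $N$ as soon as $N>2^rp^{r-1}$. The ideal need not be radical, so $p$ can be taken to be the smallest projective dimension of any scheme structure on $V(I)$.
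\end{rmk}

The proof uses Hodge theory. If $X$ is a closed subscheme of a smooth complex variety $Y$, then each $\cH^j_X(\cO_Y)$ underlies a mixed Hodge module \cite{SaitoMHM}. Its Hodge filtration $F_\bullet$ was studied by Musta\c{t}\u{a} and Popa \cite{MP}. Chen, Dirks and Olano \cite{CDO} introduced the invariant
\[ c(X)=\sup\{k\mid F_k\cH^j_X(\cO_Y)=0 \text{ for all } j>{\rm codim}_Y(X)\}, \]
which is infinite exactly when $X$ is CCI. They observe that the injectivity theorem of \cite{KS} gives $c(X)\geq 0$ for Cohen--Macaulay $X$, so that the Peskine--Szpiro theorem holds for the piece $F_0$. They also show that $c(X)=0$ for generic determinantal varieties other than points and hypersurfaces. The next theorem shows that the projective dimension nevertheless constrains every $F_k$, by a bound that is sublinear in $k$ and does not involve $\dim Y$.

We say that $X\subsetneq Y$ has \emph{type $(p,r)$} if every $\cO_{X,x}$ has projective dimension at most $p$ over $\cO_{Y,x}$, and every irreducible component of $X$ has codimension at most $r$.

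\begin{intro-theorem}\label{thm-Hodge}
Let $X$ be a closed subscheme of type $(p,r)$ in a smooth irreducible complex variety $Y$. Then, for every $k\geq 0$,
\[ F_k\cH^j_X(\cO_Y)=0 \quad\text{for all } j>1+(p-1)\min\left\{k+1,\ 3(k+1)^{1-1/r}\right\}. \]
\end{intro-theorem}

The closest earlier results concern the same filtration. By \cite[Thm.~A]{CDOExt}, the piece $F_k$ is controlled by the projective dimension of the $(k+1)$-st ordinary or symbolic power of the ideal. Burke \cite{Burke} determines which pieces $F_k$ are needed to compute the cohomological dimension. Theorem~\ref{thm-Hodge} makes no assumption on the powers of the ideal.

In codimension two, the method gives the exact answer for every $p$.

\begin{intro-theorem}\label{thm-CodimTwo}
Let $p\geq 2$.
\begin{enumerate}
\item If $X\subsetneq Y$ has type $(p,2)$ and $d\geq 1$, then
\[ F_k\cH^{d+1}_X(\cO_Y)=0\quad\text{for all } k<\sum_{i\geq 1}\max\{d-i(p-1),0\}. \]
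This range is optimal for all $p$ and $d$.
\item In the setting of Theorem~\ref{thm-Main} with $r=2$, we have
\[ \cd(S,I)\leq 1+\sqrt{(p-1)(N-1)}. \]
For each $p$ and infinitely many $N$, this is attained up to an error of less than $(p-1)/2$.
\end{enumerate}
\end{intro-theorem}

\begin{rmk}
For $r\geq 3$, we do not know whether the exponent $1-1/r$ is optimal. Example~\ref{eg-LowerBound} shows that it cannot be lowered below $1/2$.
\end{rmk}

These theorems say that a Cohen--Macaulay variety of small embedding codimension is close to being CCI. Recall that the \emph{local cohomological defect} $\lcdef(X)$ is the largest $i$ such that $\cH^{{\rm codim}_Y(X)+i}_X(\cO_Y)\neq 0$ for some local embedding in a smooth variety $Y$. We write $\underline{\Omega}^k_X$ for the Du Bois complexes.

\begin{intro-corollary}\label{cor-CM}
Let $X$ be a Cohen--Macaulay complex variety of pure dimension $n$, with embedding dimension at most $n+r$ at every point, where $r\geq 2$. Put $\delta(k)=3(r-1)(k+1)^{1-1/r}$. Then:
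\begin{enumerate}
\item $\lcdef(X)\leq 2\big(r(n+r)\big)^{1-1/r}-r$.
\item $\depth(\underline{\Omega}^k_X)\geq n-k-\delta(k)$ for all $k\geq 0$.
\item If $X$ is projective and $L$ is an ample line bundle, then
\[ \mathbb H^q(X,\underline{\Omega}^k_X\otimes L^{-1})=0\quad\text{for all } k+q<n-\delta(k). \]
\end{enumerate}
\end{intro-corollary}

Finally, we obtain a Lefschetz theorem with no hypothesis on the singular locus.

\begin{intro-corollary}\label{cor-Barth}
Let $Z\subseteq \P^n_{\C}$ be an arithmetically Cohen--Macaulay subscheme of codimension $r\geq 2$. Then the restriction map $H^i(\P^n,\Q)\to H^i(Z,\Q)$ is an isomorphism for all
\[ i<n-2\big(r(n+1)\big)^{1-1/r}. \]
\end{intro-corollary}

Barth's theorem \cite{Barth} gives the range $i\leq n-2r$ when $Z$ is smooth. For arbitrary $Z$, Faltings' bound gives a range of about $n/r$. The range in Corollary~\ref{cor-Barth} is $n-o(n)$ for fixed $r$.

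The proof of Theorem~\ref{thm-Hodge} starts from the fact that a function vanishing to order $m$ along the support of a mixed Hodge module lowers its Hodge filtration by $m$. Combining this with a free resolution of $\cO_X$, we show that each time $j$ increases by $p-1$, the first non-zero Hodge index increases by at least the order of the ideal along the relevant support. This is enough in codimension two. In higher codimension, the ideal can have small order everywhere. We then replace $\cO_X$ by its module of jets along a family of $h$-dimensional slices, and the ideal by the Fitting ideal of that module. The role of the order is taken over by the ratio $\ell_{h+1}/\ell_h$, where $\ell_h$ is the length of a general $h$-dimensional slice of $X$ through the point. If all of these ratios are small, then $\ell_{r-1}$ is small, and we bound the local cohomology directly.

\medskip

Section~\ref{sec-Hodge} contains the Hodge-theoretic part of the argument, and Section~\ref{sec-Slices} the study of slices. We combine them in Section~\ref{sec-Main}. Section~\ref{sec-Examples} proves the optimality statements, and Section~\ref{sec-Applications} the two corollaries.

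\section{The Hodge Filtration and Orders of Vanishing}\label{sec-Hodge}
Until Subsection~\ref{ss-Regular}, $Y$ is a smooth irreducible complex variety of dimension $N$, the closed subscheme $X\subsetneq Y$ has ideal $I$, and points are closed points.

We use filtered left $\cD$-modules, normalized by $F_{-1}\cO_Y=0$ and $F_0\cO_Y=\cO_Y$. For a closed subset $T\subseteq Y$, with inclusion $\iota_T$ and radical ideal $I_T$, let $I_T^{(m)}$ be the ideal of functions that vanish to order at least $m$ at every point of $T$. By the Zariski--Nagata theorem, this is the $m$-th symbolic power of $I_T$.

We will use the following standard facts.
\begin{enumerate}
\item[(H1)] The functor $M\mapsto F_kM$ is exact on ${\rm MHM}(Y)$. It therefore extends to $D^b({\rm MHM}(Y))$, and $\cH^j(F_kM)=F_k\cH^j(M)$.
\item[(H2)] The object $K=\iota_{X*}\iota_X^!\Q^H_Y[N]$ has underlying complex $R\Gamma_X(\cO_Y)$. Its cohomology $\cH^j_X(\cO_Y)$ has weights $\geq N+j$ and satisfies $F_{-1}\cH^j_X(\cO_Y)=0$; see \cite[\S4.5]{SaitoMHM} and \cite{MP}.
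\item[(H3)] If $M\in{\rm MHM}(Y)$ is supported on $T$, then $I_T\cdot F_kM\subseteq F_{k-1}M$ \cite[Lem.~3.2.6]{SaitoMHP}.
\item[(H4)] An object of $D^b({\rm MHM}(Y))$ with cohomology supported on $T$ is isomorphic to a bounded complex of mixed Hodge modules supported on $T$ \cite[(4.2.10)]{SaitoMHM}.
\item[(H5)] The direct image under a projective morphism of smooth varieties is given, on underlying filtered complexes, by the filtered $\cD$-module direct image; see \cite[Thms.~2.14, 4.3]{SaitoMHM} and \cite[\S2]{SaitoMHC}.
\end{enumerate}

\subsection{Supports and Symbolic Powers}
The first lemma, which is well known, lets us replace a complex by one with smaller support without changing a given part of its Hodge filtration.

\begin{lem}\label{lem-Support}
Let $M\in D^b({\rm MHM}(Y))$, and assume that $F_k\cH^j(M)$ is supported on $T$ for all $j$. Then $F_a(\iota_{T*}\iota_T^!M)\to F_aM$ is a quasi-isomorphism for all $a\leq k$.
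\end{lem}
\begin{proof}
We may assume that $Y$ is affine. Let $\eta\colon U=Y\setminus T\to Y$ be the inclusion. The cone of $\iota_{T*}\iota_T^!M\to M$ is $\eta_*\eta^*M$, so by (H1) it suffices to show that $F_k(\eta_*M')$ is acyclic whenever $M'\in{\rm MHM}(U)$ satisfies $F_kM'=0$. A \v{C}ech resolution reduces this to the case $U=\{f\neq 0\}$.

After the graph embedding along $f$, with new coordinate $t$, the Hodge filtration on the open direct image has the form
\[ F_k=\sum_{i\geq 0}\de_t^i\big(V\cap \eta_*\eta^*F_{k-i}\big), \]
where $V$ is a fixed step of the $V$-filtration; see \cite[3.2.2, 3.2.3]{SaitoMHP} and \cite[Prop.~2.8]{SaitoMHM}. Hence a step of the Hodge filtration is zero if it is zero over $U$.
\end{proof}

Iterating (H3) shows that $I_T^m$ lowers the Hodge filtration by $m$. We need this for symbolic powers. For $M=\cH^j_X(\cO_Y)$, $T=X$ and $m=k+1$, the following statement is also a consequence of \cite[Thm.~A]{CDOExt}.

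\begin{prop}\label{prop-Symbolic}
Let $M\in{\rm MHM}(Y)$ be supported on a closed subset $T\subsetneq Y$. Then
\[ I_T^{(m)}\cdot F_kM\subseteq F_{k-m}M\quad\text{for all } k \text{ and all } m\geq 1. \]
\end{prop}
\begin{proof}
We may assume that $Y$ is affine. Fix $f\in I_T^{(m)}$. Choose a projective birational morphism $\mu\colon Y'\to Y$, with $Y'$ smooth, such that $E=\mu^{-1}(T)_{\rm red}$ is a divisor. Since $Y$ is smooth, $\Q^H_Y$ is a direct summand of $\mu_*\Q^H_{Y'}$. By the projection formula, $M$ is then a direct summand of $\cH^0(\mu_*\mu^*M)$, and it suffices to prove that $f$ lowers the Hodge filtration of the latter by $m$.

By (H4), we can represent $\mu^*M$ by a complex of modules supported on $E$. Let $M'$ be the direct image of this complex under the graph embedding $Y'\to Y'\times Y$, and let $\pi\colon Y'\times Y\to Y$ be the projection. The terms of $M'$ are supported on the graph $\Gamma$ of $\mu\vert_E$. As $\Gamma$ is a reduced local complete intersection, we have $I_\Gamma^{(m)}=I_\Gamma^m$. The function $\pi^*f$ vanishes to order at least $m$ at each point of $\Gamma$, and so it lies in $I_\Gamma^m$. By (H3), it lowers the Hodge filtration of every term of $M'$ by $m$.

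Let $R$ be the total complex of the relative de Rham complex of $M'$ over $Y$. Its differential is $\pi^{-1}\cO_Y$-linear, and we have shown that $f\cdot F_kR\subseteq F_{k-m}R$. By (H5), the sheaf $F_k\cH^0(\mu_*\mu^*M)$ is the image of $R^0\pi_*(F_kR)\to R^0\pi_*(R)$. The claim follows.
\end{proof}

\subsection{Test Complexes}
We now bring in free resolutions. It will be important to allow complexes that are exact only away from $X$.

\begin{defi}
A \emph{test complex} for $X$ of length at most $e+1$ is a complex of vector bundles
\[ P=\big[P^{-e-1}\to\dots\to P^{-1}\to P^0=\cO_Y\big] \]
that is exact on $Y\setminus X$. Its \emph{ideal} $\fa(P)$ is the image of $P^{-1}\to\cO_Y$.
\end{defi}

For example, if $X$ has type $(p,r)$, then locally a resolution of $\cO_X$ is a test complex of length at most $p$, with ideal $I$.

\begin{prop}\label{prop-Key}
Let $T\subseteq X$ be closed, and let $b\geq 1$, $m\geq 1$, $e\geq 0$ and $k$ be integers. Assume that
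\begin{enumerate}
\item $F_{k-m}\cH^j_X(\cO_Y)=0$ for all $j>b$,
\item $F_k\cH^j_X(\cO_Y)$ is supported on $T$ for all $j>b$,
\item near each point of $T$, there is a test complex $P$ of length at most $e+1$ with $\fa(P)\subseteq I_T^{(m)}$.
\end{enumerate}
Then $F_k\cH^j_X(\cO_Y)=0$ for all $j>b+e$.
\end{prop}
\begin{proof}
We may assume that $Y=\Spec(S)$ and that $P$ is defined on all of $Y$. Morphisms below are taken in the derived category of $S$-modules. Put $M=\tau^{>b}K$, with $K$ as in (H2), and fix $j>b+e$.

We first show that
\begin{equation}\label{eq-HomVanishing}
\Hom(P,M[j])=0.
\end{equation}
Consider the exact sequence
\[ \Hom(P,K[j])\to\Hom(P,M[j])\to\Hom\big(P,(\tau^{\leq b}K)[j+1]\big). \]
The dual complex $P^\vee$ has terms in degrees $0,\dots,e+1$. The group on the right is $H^{j+1}(P^\vee\otimes\tau^{\leq b}K)$, which vanishes because $j+1>b+e+1$. Since $P^\vee$ is exact away from $X$, we have $P^\vee\otimes R\Gamma_X(S)\cong P^\vee$. The group on the left is therefore $H^j(P^\vee)$, which vanishes because $j>e+1$. This proves \eqref{eq-HomVanishing}.

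By (H4), we can represent $\iota_{T*}\iota_T^!M$ by a complex $M'$ of modules supported on $T$. Lemma~\ref{lem-Support} and assumption (2) give $F_aM'\cong F_aM$ for $a\leq k$. By assumption (1), the complex $F_{k-m}M'$ is thus acyclic, and so
\[ F_kM\cong C:=F_kM'/F_{k-m}M'. \]
By Proposition~\ref{prop-Symbolic} and assumption (3), every term of $C$ is annihilated by $\fa(P)$.

Now let $\alpha\in F_kH^j(M)\cong H^j(C)$. A cocycle representing $\alpha$ defines a map of complexes $S/\fa(P)\to C[j]$. Consequently, the morphism $S\to M[j]$ corresponding to $\alpha$ factors as
\[ S\to P\to S/\fa(P)\to C[j]\cong F_kM[j]\to M[j]. \]
It is zero by \eqref{eq-HomVanishing}. Hence $\alpha=0$ in $H^j(M)=H^j_I(S)$.
\end{proof}

Already the choice $T=X$ gives the first bound in Theorem~\ref{thm-Hodge}.

\begin{cor}\label{cor-Linear}
If $X$ has type $(p,r)$ and $k\geq 0$, then $F_k\cH^j_X(\cO_Y)=0$ for all $j>1+(p-1)(k+1)$.
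\end{cor}
\begin{proof}
Argue by induction on $k$, starting from $F_{-1}=0$. Apply Proposition~\ref{prop-Key} to a resolution of $\cO_X$, with $T=X$, $m=1$, $e=p-1$ and $b=1+(p-1)k$.
\end{proof}

\subsection{Codimension Bounds}
To pass from the Hodge filtration to the cohomological dimension, we use Hodge symmetry. The next lemma is a variant of \cite[Thm.~C]{CDO}; see also \cite{PP,Burke}. We include the proof because $X$ need not be equidimensional.

\begin{lem}\label{lem-Codim}
If $F_{k-1}\cH^j_X(\cO_Y)=0$, then every irreducible component of $\Supp\cH^j_X(\cO_Y)$ has codimension at least $j+2k$ in $Y$.
\end{lem}
\begin{proof}
Let $Z$ be a component, of codimension $s$. After shrinking $Y$, we may assume that $Z$ is smooth and that $\cH^j_X(\cO_Y)=\iota_{Z*}V[N-s]$ for a non-zero variation of mixed Hodge structure $V$ on $Z$. By (H2), the weights of $V$ are at least $j+s$. The formula for the direct image under a closed embedding gives
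\begin{equation}\label{eq-ClosedEmbedding}
F_a\big(\iota_{Z*}V[N-s]\big)=0\iff F^{s-a}V=0.
\end{equation}
Thus $F^{s-k+1}V=0$. By Hodge symmetry on ${\rm Gr}^WV$, the weights of $V$ are at most $2(s-k)$. Hence $j+s\leq 2(s-k)$.
\end{proof}

\section{Slices and Modules of Jets}\label{sec-Slices}
Proposition~\ref{prop-Key} is most useful when $m$ is large compared with $e$. In this section, we construct test complexes for which these two numbers are governed by consecutive terms of a sequence of local invariants. We then show that the last term of the sequence bounds the local cohomological dimension.

\subsection{Lengths of Slices}
\begin{defi}
For $y\in Y$ and $0\leq h\leq N$, we define
\[ \ell_h(y)=\min\ \len\big(\cO_{Y,y}/(I,u_{h+1},\dots,u_N)\big)\in\{0,1,2,\dots,\infty\}, \]
where the minimum is over all regular systems of parameters $u_1,\dots,u_N$ of $\cO_{Y,y}$.
\end{defi}

Thus $\ell_h(y)=0$ for $y\notin X$. For $y\in X$, we have $\ell_0(y)=1$, and $\ell_1(y)$ is the order of $I$ at $y$.

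Suppose that $Y=\Spec(S)$ has \'etale coordinates $u_1,\dots,u_N$, with dual vector fields $\de_1,\dots,\de_N$. Fix $h$. For $m\geq 1$, put $S_m=S[z_1,\dots,z_h]/(z)^m$, and consider the Taylor expansion in the first $h$ coordinates,
\[ \theta\colon S\to S_m,\qquad \theta(f)=\sum_{|\alpha|<m}\frac{\de_1^{\alpha_1}\cdots\de_h^{\alpha_h}f}{\alpha!}\,z^\alpha. \]
This is a ring homomorphism. We define the \emph{module of jets}
\[ Q_m=S_m/\theta(I)S_m, \]
which we regard as an $S$-module through the inclusion $S\subseteq S_m$, and not through $\theta$.

\begin{lem}\label{lem-Jets}
The $S$-module $Q_m$ is finitely generated, has support $X$, and satisfies $\pd_S(Q_m)\leq\pd_S(S/I)$. Its fiber at $y\in Y$ is $A_y/\fm_y^mA_y$, where
\[ A_y=\cO_{Y,y}/\big(I,\,u_{h+1}-u_{h+1}(y),\dots,u_N-u_N(y)\big). \]
\end{lem}
\begin{proof}
The claim about the support holds because $(z)$ is nilpotent and $Q_m/(z)Q_m=S/I$. The $\C[z]$-linear extension of $\theta$ is the automorphism $\exp(\sum z_i\de_i)$ of $S_m$, so $\theta$ is flat. Base change along $\theta$ therefore turns a finite projective resolution of $S/I$ into a resolution of $Q_m$ by projective $S_m$-modules. These are also projective over the subring $S$. The description of the fiber is Taylor's formula on the slice through $y$.
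\end{proof}

We will use the following consequence of Nakayama's lemma: if $A$ is a quotient of a Noetherian local ring with maximal ideal $\fm$, then
\begin{equation}\label{eq-Nakayama}
\min\{m,\len(A)\}\leq\len(A/\fm^mA)\leq\len(A).
\end{equation}

\begin{lem}\label{lem-Semicontinuous}
For every integer $g\geq 0$, the condition $\ell_h\leq g$ is open on $Y$.
\end{lem}
\begin{proof}
Suppose that $\ell_h(x)\leq g$, and choose coordinates near $x$ that compute $\ell_h(x)$. The fiber of $Q_{g+1}$ has dimension at most $g$ at $x$, and hence at all points $y$ near $x$. By \eqref{eq-Nakayama}, this forces $\len(A_y)\leq g$.
\end{proof}

\subsection{Test Complexes from Fitting Ideals}
The construction below uses exterior powers of complexes, as in \cite{Weyman}. We need no acyclicity statement for them.

\begin{prop}\label{prop-Fitting}
Assume that $X$ has type $(p,r)$. Let $0\leq h<N$, and let $x\in X$ satisfy $\ell_h(x)\leq g<\infty$. For every $m\geq 1$, there is a test complex $P$ of length at most $(p-1)g+1$ on a neighborhood of $x$ such that, at every point $y$ of that neighborhood,
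\[ {\rm ord}_y\,\fa(P)\geq\min\{m,\ell_{h+1}(y)\}. \]
\end{prop}
\begin{proof}
Choose coordinates that compute $\ell_h(x)$, and form $Q_m$. Its fiber at $x$ has dimension at most $g$. After shrinking $Y=\Spec(S)$, we therefore have a surjection $S^g\to Q_m$. By Lemma~\ref{lem-Jets}, the kernel has a resolution $G$ by finitely generated projective modules in degrees $-(p-1),\dots,0$. The resulting map of complexes $\epsilon\colon G\to S^g$ is a quasi-isomorphism away from $X$.

The same holds for $\epsilon^{\otimes g}\colon G^{\otimes g}\to(S^g)^{\otimes g}$. This map is equivariant for the symmetric group, acting with the Koszul sign rule. Applying the idempotent $\frac{1}{g!}\sum_\sigma{\rm sgn}(\sigma)\sigma$, we obtain a direct summand
\[ \textstyle\bigwedge^gG\to\bigwedge^gS^g\cong S, \]
which is again a quasi-isomorphism away from $X$. Its source is a complex of finitely generated projective modules in degrees $-(p-1)g,\dots,0$. Its cone $P$ is thus a test complex of length at most $(p-1)g+1$. The ideal of $P$ is the image of $\bigwedge^gG^0\to\bigwedge^gS^g$, that is,
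\[ \fa(P)=\Fitt_0(Q_m). \]

This ideal is non-zero because $X\neq Y$. Let $\nu$ be its order at $y$. For a general vector $w\in\C^N$, the formal arc $u=u(y)+sw$ maps it onto $(s^\nu)\subseteq\C[[s]]$. Fitting ideals commute with base change, so $\nu$ is the length of
\[ Q_m\otimes_S\C[[s]]=B/(z)^mB,\qquad\text{where } B=\C[[s,z]]\big/\big(f(u(y)+sw+z)\mid f\in I\big). \]
Here $z$ stands for $(z_1,\dots,z_h,0,\dots,0)$, and $f$ for its Taylor series at $y$. Since $h<N$ and $w$ is general, $(s,z)$ parametrizes a linear slice of dimension $h+1$ through $y$. Hence $\len(B)\geq\ell_{h+1}(y)$. As $(z)^m\subseteq(s,z)^m$, the inequality \eqref{eq-Nakayama} gives $\nu\geq\min\{m,\ell_{h+1}(y)\}$.
\end{proof}

\subsection{Slices of Dimension $r-1$}
The next bound does not involve the projective dimension. It rests on the fact that a finite projection along $(r-1)$-dimensional slices maps $X$ onto a set defined by one equation.

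\begin{prop}\label{prop-LastSlice}
Assume that every irreducible component of $X$ has codimension at most $r$, where $2\leq r\leq N$. If $x\in X$ and $\ell_{r-1}(x)=g<\infty$, then
\[ \cH^j_X(\cO_Y)_x=0\quad\text{for all } j>(r-1)g+1. \]
\end{prop}
\begin{proof}
Put $h=r-1$, and choose coordinates that compute $\ell_h(x)$. The morphism $X\to\A^{N-h}$ given by $u_{h+1},\dots,u_N$ is quasi-finite at $x$. By \cite[18.12.1]{EGA}, there are an affine \'etale neighborhood $(B,o)$ of the origin and an open subscheme $X'\subseteq X\times_{\A^{N-h}}B$, finite over $B$, whose only point above $o$ is $(x,o)$. That fiber has length $g$. After shrinking $B$, the $\cO(B)$-module $\cO(X')$ is generated by $g$ elements. By the Cayley--Hamilton theorem, for each $i\leq h$ there is a monic polynomial $f_i\in\cO(B)[u_i]$ of degree $g$ that vanishes on $X'$.

The statement is \'etale local. We may thus replace $Y$ by a small affine neighborhood $\Spec(S)$ of $(x,o)$ in $Y\times_{\A^{N-h}}B$, and assume that $f_1,\dots,f_h$ vanish on $X$. For $a\in\{1,\dots,g\}^h$, put
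\[ Z_a=X\cap\{\de_i^{\,s}f_i=0\text{ for all } i\leq h,\ 0\leq s<a_i\},\qquad v_a=\prod_{i\leq h}\de_i^{\,a_i}f_i. \]
For a closed set $Z$, a function $v$ and a complex $C$, there is an exact triangle
\[ R\Gamma_{Z\cap\{v=0\}}(C)\to R\Gamma_Z(C)\to R\Gamma_Z(C)[1/v]\xrightarrow{+1}. \]
Apply this successively with $v=\de_if_i,\de_i^2f_i,\dots$, for $i=1,\dots,h$ in turn. Since $\de_i^gf_i=g!$ is a unit, we find that $R\Gamma_X(S)$ is an iterated extension of the complexes $R\Gamma_{Z_a}(S)[1/v_a]$. It therefore suffices to show that $\cH^j_{Z_a}(\cO_Y)_y=0$ for $j>hg+1$ and for every $y\in Z_a$ with $v_a(y)\neq 0$. By the analytic Nullstellensatz and the faithful flatness of $\cO_{Y,y}\to\cO^{\rm an}_{Y,y}$, it is enough to define the set $Z_a$ near $y$ by at most $hg+1$ holomorphic functions.

Use $(t,w)=u-u(y)\in\C^h\times\C^{N-h}$ as analytic coordinates at $y$. Then $f_i$ depends only on $(t_i,w)$, and $f_i(t_i,0)$ has a zero of order exactly $a_i$ at $t_i=0$. Choose a small disc $D\subseteq\C$ and then a small polydisc $D'\subseteq\C^{N-h}$ such that, for every $w\in D'$, the function $f_i(\cdot,w)$ has exactly $a_i$ zeros in $D$, counted with multiplicity, all lying in a fixed compact subset of $D$. The projection
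\[ X\cap(D^h\times D')\to D' \]
is then proper with finite fibers. Its image is an analytic set whose components all have dimension at least $N-r=\dim D'-1$. Near $w=0$, this image is the zero set of one holomorphic function $\psi$, possibly $\psi=0$.

Suppose that $(t,w)\in D^h\times D'$ satisfies $\de_i^{\,s}f_i=0$ for all $i\leq h$ and $s<a_i$. Then $t_i$ accounts for all the zeros of $f_i(\cdot,w)$ in $D$, so $(t,w)$ is the only common zero of $f_1,\dots,f_h$ in $D^h\times\{w\}$. Hence $(t,w)\in X$ if and only if $\psi(w)=0$. Thus $Z_a$ is defined near $y$ by $\psi$ together with the $a_1+\dots+a_h\leq hg$ functions $\de_i^{\,s}f_i$.
\end{proof}

\section{The Vanishing Theorems}\label{sec-Main}
\subsection{Arbitrary Codimension}
We now combine the two previous sections. The following is a more precise form of Theorem~\ref{thm-Hodge}, with a parameter $\lambda$ to be optimized.

\begin{thm}\label{thm-Parameter}
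Let $X\subsetneq Y$ have type $(p,r)$, with $r\geq 2$. For all integers $\lambda\geq 1$ and $k\geq 0$, we have $F_k\cH^j_X(\cO_Y)=0$ whenever
\[ j>1+(r-1)\lambda^{r-1}+(p-1)\left(1+\lambda+\dots+\lambda^{r-2}+\left\lfloor\frac{k}{\lambda}\right\rfloor\right). \]
\end{thm}
\begin{proof}
After replacing $X$ and $Y$ by their products with an affine space, we may assume that $r\leq N$. For $0\leq h\leq r-1$, put
\[ V_h=\{y\in Y\mid\ell_i(y)\leq\lambda^i\text{ for some } i \text{ with } h\leq i\leq r-1\}. \]
By Lemma~\ref{lem-Semicontinuous}, these sets are open, and $V_{r-1}\subseteq\dots\subseteq V_0=Y$. They all contain $Y\setminus X$. Define
\[ b_h(k)=1+(r-1)\lambda^{r-1}+(p-1)\left(\sum_{i=h}^{r-2}\lambda^i+\left\lfloor\frac{k}{\lambda}\right\rfloor\right). \]
We prove by descending induction on $h$ that
\begin{equation}\label{eq-Induction}
F_k\cH^j_X(\cO_Y)\vert_{V_h}=0\quad\text{for all } k\geq 0\text{ and } j>b_h(k).
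\end{equation}
The case $h=0$ is the theorem, and the case $h=r-1$ follows from Proposition~\ref{prop-LastSlice}.

Let $h\leq r-2$, assume \eqref{eq-Induction} for $h+1$, and argue by induction on $k$. We apply Proposition~\ref{prop-Key} on $V_h$, with
\[ T=V_h\setminus V_{h+1},\qquad m=\lambda^{h+1},\qquad e=(p-1)\lambda^h,\qquad b=b_h(k)-e. \]
Note that $b=b_{h+1}(k)\geq 1$, so assumption (2) holds by the induction on $h$. If $k<m$, assumption (1) holds by (H2). If $k\geq m$, then $b=b_h(k-m)$, so it holds by the induction on $k$. Finally, every point $y\in T$ satisfies
\[ \ell_h(y)\leq\lambda^h\qquad\text{and}\qquad\ell_{h+1}(y)>\lambda^{h+1}=m. \]
Proposition~\ref{prop-Fitting}, with $g=\lambda^h$, therefore gives assumption (3). We conclude that $F_k\cH^j_X(\cO_Y)$ vanishes on $V_h$ for $j>b+e=b_h(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Hodge}]
We may take $r$ to be the largest codimension of a component of $X$, so that $r\leq p$. If $r=1$, then $X_{\rm red}$ is a divisor and there is nothing to prove. Let $r\geq 2$, and put $\xi=(k+1)^{1/r}$. In view of Corollary~\ref{cor-Linear}, it remains to prove the vanishing for $j>1+3(p-1)\xi^{r-1}$. If $\xi<2$, then $k+1<2\xi^{r-1}$, and this also follows from that corollary.

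If $\xi\geq 2$, put $\lambda=\lfloor\xi\rfloor\geq 2$ and $\rho=\xi/\lambda\in[1,2]$. Then
\[ 1+\lambda+\dots+\lambda^{r-1}+\frac{k}{\lambda}\leq 2\lambda^{r-1}+\rho\,\xi^{r-1}\leq\Big(\frac{2}{\rho}+\rho\Big)\xi^{r-1}\leq 3\xi^{r-1}. \]
As $r\leq p$, the claim follows from Theorem~\ref{thm-Parameter}.
\end{proof}

\subsection{Codimension Two}
For $r=2$, we only need resolutions of $\cO_X$, and we can let $m$ grow at each step. For $p\geq 2$ and $d\geq 1$, write
\[ \kappa_p(d)=\sum_{i\geq 1}\max\{d-i(p-1),0\}. \]

\begin{proof}[Proof of the vanishing in Theorem~\ref{thm-CodimTwo}(1)]
We may assume that $N\geq 2$. For $b\geq 1$, let $k(b)\geq 0$ be the least $k$ such that $F_k\cH^j_X(\cO_Y)\neq 0$ for some $j>b$, with $k(b)=\infty$ if there is none. It suffices to prove that
\[ k(b+p-1)\geq k(b)+b, \]
since $k(d)\geq\kappa_p(d)$ then follows by induction on $d$. We may assume that $k(b)$ is finite.

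Let $T$ be the union of the supports of the modules $\cH^j_X(\cO_Y)$ for $j>b$. By Proposition~\ref{prop-LastSlice}, we have $\ell_1\geq b$ on $T$. In other words, $I\subseteq I_T^{(b)}$. Now apply Proposition~\ref{prop-Key} to a resolution of $\cO_X$, with $m=b$, $e=p-1$ and $k=k(b)+b-1$.
\end{proof}

We record another expression for $\kappa_p(d)$. Put $g=\min\{d,p-1\}$, and write $d=n_1+\dots+n_g$ with positive integers $n_a$ that differ from each other by at most one. For every $i\geq 1$, we have $\sum_a\max\{n_a-i,0\}=\max\{d-i(p-1),0\}$. Summing over $i$ gives
\begin{equation}\label{eq-Kappa}
\kappa_p(d)=\sum_{a=1}^g\binom{n_a}{2},\qquad\text{and hence}\qquad d+2\kappa_p(d)=\sum_{a=1}^gn_a^2\geq\frac{d^2}{p-1}.
\end{equation}

\subsection{Regular Local Rings}\label{ss-Regular}
For local rings of complex varieties, the bounds on cohomological dimension now follow from Lemma~\ref{lem-Codim}. To treat an arbitrary regular local ring, we descend the ideal to a smooth algebra, in the manner of \cite{PS}. That algebra may have much larger dimension, but the vanishing theorems above do not involve the dimension.

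\begin{prop}\label{prop-Transfer}
Let $S$, $I$, $N$, $p$ and $r$ be as in Theorem~\ref{thm-Main}, and assume that $H^i_I(S)\neq 0$. Then there are a smooth irreducible complex variety $Y$, a closed subscheme $X\subsetneq Y$ of type $(p,r)$, and integers $j\geq i$ and $k\geq 0$ such that
\[ F_k\cH^j_X(\cO_Y)\neq 0\qquad\text{and}\qquad i+2k\leq N. \]
\end{prop}
\begin{proof}
After completing, we may assume that $S=L[[x_1,\dots,x_N]]$ for a field $L$ of characteristic zero. Let $\fm$ be the maximal ideal, and put $J=\sqrt I$.

\smallskip
\noindent\emph{Step 1: descent to a smooth algebra.}
For a finite complex of free modules $G_\bullet$, let $\Delta_s(G)$ be the ideal of minors of $G_s\to G_{s-1}$ of the expected size $\sum_{a\geq s}(-1)^{a-s}\,{\rm rank}\,G_a$. Over a regular ring, the Buchsbaum--Eisenbud criterion \cite[Thm.~1.4.13]{BH} says that $G$ is a resolution if and only if $\hgt\Delta_s(G)\geq s$ for all $s\geq 1$. In that case, a prime contains $\Delta_s(G)$ if and only if $H_0(G)$ has projective dimension at least $s$ there.

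Let $G$ and $G'$ be the minimal free resolutions of $S/I$ and $S/J$. A prime of height $s$ containing $\Delta_s(G')$ is associated to $S/J$, by the Auslander--Buchsbaum formula. Hence
\begin{equation}\label{eq-Heights}
\hgt\Delta_s(G')>s\quad\text{for all } s>r.
\end{equation}
For each proper ideal $\Delta$ among the $\Delta_s(G)$ and $\Delta_s(G')$, choose a list $w_\Delta$ of $N-\hgt\Delta$ elements of $\fm$ such that $\Delta+(w_\Delta)$ is $\fm$-primary. For some $a\geq 1$, we then have
\begin{equation}\label{eq-Containments}
(x_1,\dots,x_N)^a\subseteq\Delta+(w_\Delta)\qquad\text{and}\qquad J^a\subseteq I\subseteq J.
\end{equation}

By Popescu's theorem \cite{Popescu}, $S$ is a filtered colimit of smooth $L[x_1,\dots,x_N]$-algebras. The complexes $G$ and $G'$, the lists $w_\Delta$ and the containments \eqref{eq-Containments} involve finitely many elements and equations, so they descend to one of these algebras. Let $A$ be its localization at the preimage of $\fm$. We denote the descended objects over $A$ by a subscript $0$.

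The sequence $x_1,\dots,x_N$ is regular in $A$. By \eqref{eq-Containments},
\[ \dim A/\Delta_0\leq(\dim A-N)+(N-\hgt\Delta), \]
so that $\hgt\Delta_0\geq\hgt\Delta$. It follows that $G_0$ and $G_0'$ are resolutions of $A/I_0$ and $A/J_0$, and that $G'_0$ satisfies \eqref{eq-Heights}. A minimal prime of $J_0$ of height $s$ contains $\Delta_s(G'_0)$, and so $s\leq r$. Since $I_0$ and $J_0$ have the same radical, we conclude that $\pd_A(A/I_0)\leq p$, that the minimal primes of $I_0$ have height at most $r$, and that $I_0S=I$.

\smallskip
\noindent\emph{Step 2: base change.}
We have $R\Gamma_I(S)\cong R\Gamma_{I_0}(A)\otimes^{\mathbf L}_AS$. Hence there is some $j\geq i$ such that $H=H^j_{I_0}(A)$ satisfies $\Tor^A_{j-i}(H,S)\neq 0$. Let $t$ be the least height of a prime in the support of $H$. We claim that
\begin{equation}\label{eq-TorBound}
j-i\geq t-N.
\end{equation}

Let $\fq$ be a prime in the support of $H$, with residue field $\mathbf k(\fq)$. By Lyubeznik's theorem \cite[Thm.~3.4]{Lyu93}, the injective dimension of $H_\fq$ is at most the dimension of its support, and hence at most $\hgt\fq-t$. Self-duality of the Koszul complex gives
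\[ \Tor^A_s\big(H,\mathbf k(\fq)\big)\cong\Ext^{\hgt\fq-s}_{A_\fq}\big(\mathbf k(\fq),H_\fq\big)=0\quad\text{for } s<t. \]
The same vanishing is trivial for the other primes of $A$. Therefore $\Tor^A_s(H,\mathbf k(\fp))=0$ for all $s<t$ and all primes $\fp$ of $S$.

We now show by induction on $e\geq 0$ that $\Tor^A_s(H,W)=0$ for $s<t-e$ and for every $S$-module $W$ whose support has dimension at most $e$. Using filtered colimits and prime filtrations, we may assume that $W=S/\fp$. In the exact sequence
\[ 0\to S/\fp\to\mathbf k(\fp)\to W'\to 0, \]
the support of $W'$ has dimension at most $e-1$, and $W'=0$ if $e=0$. The long exact sequence of $\Tor$ completes the induction. Taking $W=S$ proves \eqref{eq-TorBound}.

\smallskip
\noindent\emph{Step 3: change of ground field.}
The pair $(A,I_0)$ is a localization of a pair $(A_1,I_1)$, with $A_1$ a smooth domain over $L$, that satisfies the same bounds on projective dimension and heights. This pair is defined over a finitely generated subfield of $L$, which we embed in $\C$. Extension of the ground field preserves the projective dimension, the heights of the minimal primes, and the least height of a prime in the support of the $j$-th local cohomology module. Passing to a suitable connected component over $\C$, we obtain $X\subsetneq Y$ of type $(p,r)$ such that $\cH^j_X(\cO_Y)$ is non-zero and its support has a component of codimension at most $t$.

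Let $k$ be the least integer with $F_k\cH^j_X(\cO_Y)\neq 0$. Lemma~\ref{lem-Codim} gives $j+2k\leq t$, and then \eqref{eq-TorBound} gives $i+2k\leq N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Main}]
If $r=1$, then $\sqrt I$ is principal and $\cd(S,I)=1$. Let $r\geq 2$, and put $\xi=(pN)^{1/r}$. We must show that $\cd(S,I)\leq 2\xi^{r-1}$. If $\xi\leq 2p$, then $2\xi^{r-1}=2pN/\xi\geq N$, and the claim is Grothendieck's vanishing theorem.

Otherwise, put $\lambda=\lfloor\xi/2\rfloor\geq p$. Apply Proposition~\ref{prop-Transfer} with $i=\cd(S,I)$, and then Theorem~\ref{thm-Parameter}. Since $k\leq N/2$ and $(p-1)(1+\lambda+\dots+\lambda^{r-2})\leq\lambda^{r-1}-1$, we obtain
\[ \cd(S,I)\leq r\lambda^{r-1}+\frac{(p-1)N}{2\lambda}. \]
The first term is at most $r2^{1-r}\xi^{r-1}\leq\xi^{r-1}$. As $\lambda\geq p$, we have $(p-1)/\lambda\leq p/(\lambda+1)<2p/\xi$. The second term is thus at most $pN/\xi=\xi^{r-1}$.
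\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm-CodimTwo}(2)]
Write $\cd(S,I)=d+1$. We may assume that $d\geq 1$. Take $j\geq d+1$ and $k$ as in Proposition~\ref{prop-Transfer}. By the first part of the theorem, $k\geq\kappa_p(j-1)\geq\kappa_p(d)$. Using \eqref{eq-Kappa}, we get
\[ N\geq d+1+2\kappa_p(d)\geq 1+\frac{d^2}{p-1}.\qedhere \]
\end{proof}

\section{Examples: Unions of Determinantal Varieties}\label{sec-Examples}
In this section, we prove the optimality statements of Theorem~\ref{thm-CodimTwo}. For a single generic determinantal variety, the cohomological dimension is computed in \cite{BS} and the Hodge filtration in \cite{Perlman}. For matrices with one column, the construction below gives unions of linear spaces, as in \cite{Lyu85}. We only need the top cohomology of the complement, which we compute directly.

Fix $r\geq 2$ and positive integers $n_1,\dots,n_g$. Let $Y_a$ be the space of $(n_a+r-1)\times n_a$ matrices, let $I_a$ be the ideal of maximal minors, and let $U_a\subseteq Y_a$ be the set of matrices of full rank. Put
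\[ Y=\prod_aY_a,\qquad I=I_1\cdots I_g\cong I_1\otimes_\C\dots\otimes_\C I_g, \]
and let $X$ be the subscheme defined by $I$. Each $I_a$ is a prime of height $r$, and by the Eagon--Northcott resolution it has projective dimension $r-1$ as a module. Hence $X$ has type $(g(r-1)+1,r)$. Its complement is $U=\prod_aU_a$. We write
\[ N=\sum_an_a(n_a+r-1),\qquad d=(r-1)\sum_an_a,\qquad k=\sum_a\binom{n_a}{2}. \]

\begin{prop}\label{prop-Example}
In the notation above, $\cd(\cO_{Y,0},I)\geq d+1$. If $r=2$, then $F_k\cH^{d+1}_X(\cO_Y)\neq 0$.
\end{prop}
\begin{proof}
Choosing the columns one at a time exhibits $U_a$ as an iterated locally trivial fibration. Its fibers are the products of an affine space with $\C^s\setminus\{0\}$, for $r\leq s\leq n_a+r-1$. These are simply connected, and their top cohomology is $\Q(-s)$, in degree $2s-1$. Adding up the degrees and twists, we find that the top non-zero cohomology of $U$ is
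\[ H^{N+d}(U,\Q)\cong\Q(k-N). \]
With $K$ as in (H2), this group equals $\mathbb H^{d+1}(Y,K)$. In the spectral sequence
\[ E_2^{s,j}=\mathbb H^s(Y,\cH^jK)\Longrightarrow\mathbb H^{s+j}(Y,K), \]
Artin vanishing gives $E_2^{s,j}=0$ for $s>0$. Hence $\cH^j_X(\cO_Y)\neq 0$ for some $j\geq d+1$. Its support is a cone, and so contains the origin.

Now let $r=2$. Then $I_a$ has $n_a+1$ generators, and away from the origin of $Y_a$ it is locally generated by $n_a$ elements. By the K\"unneth formula for $U$, the module $\cH^j_X(\cO_Y)$ vanishes for $j>d+1$ and is supported at the origin for $j=d+1$. In that degree, it is the direct image of a mixed Hodge structure $V$. The spectral sequence gives $V=E_2^{0,d+1}\cong\Q(k-N)$, and the claim follows from \eqref{eq-ClosedEmbedding}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm-CodimTwo}]
Take $r=2$. Given $p$ and $d$, choose $n_1,\dots,n_g$ as in \eqref{eq-Kappa}. Then $X$ has type $(p,2)$ and $k=\kappa_p(d)$, so the range in (1) is optimal by Proposition~\ref{prop-Example}.

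For (2), take $g=p-1$ and $n_1=\dots=n_g=n$. Then $N=gn(n+1)$ and $\cd(\cO_{Y,0},I)\geq 1+gn$, whereas $1+\sqrt{g(N-1)}<1+gn+g/2$.
\end{proof}

\begin{eg}\label{eg-LowerBound}
For any $r\geq 2$, take $n_1=\dots=n_g=n$ and $p=g(r-1)+1$. As $n\to\infty$, Proposition~\ref{prop-Example} gives
\[ \cd(\cO_{Y,0},I)\geq 1+gn(r-1)\sim\sqrt{(r-1)(p-1)N}. \]
For $g=1$, the quotient is Cohen--Macaulay. Thus the best exponent of $N$ in Theorem~\ref{thm-Main} lies between $1/2$ and $1-1/r$, also in the Cohen--Macaulay case.
\end{eg}

\section{Applications to Cohen--Macaulay Varieties}\label{sec-Applications}
We finish by translating the vanishing theorems into statements about Du Bois complexes and singular cohomology.

\subsection{Depth and Dual Vanishing}
The translation follows \cite[\S2]{CDO}. For $X$ of pure dimension $n$, put $\mathbf D^H_X=\mathbf D(\Q^H_X[n])(-n)$, and let $\mathbb D$ denote Grothendieck duality. Saito's description of the Du Bois complex \cite{SaitoMHC}, together with duality, gives
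\begin{equation}\label{eq-DuBois}
{\rm Gr}^F_{k-n}{\rm DR}(\mathbf D^H_X)\cong\mathbb D(\underline{\Omega}^k_X)[k-n].
\end{equation}
For a closed embedding in a smooth variety $Y$ of dimension $n+r$, we also have
\begin{equation}\label{eq-LocCoh}
{\rm Gr}^F_{k-n}{\rm DR}(\cH^i\mathbf D^H_X)\cong{\rm Gr}^F_{k-n-r}{\rm DR}\big(\cH^{r+i}_X(\cO_Y)\big).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor-CM}]
Locally, $X$ embeds in a smooth variety $Y$ of dimension $n+r$. By the Auslander--Buchsbaum formula, it has type $(r,r)$ there. Part (1) is then Theorem~\ref{thm-Main}.

By Theorem~\ref{thm-Hodge}, we have $F_k\cH^{r+i}_X(\cO_Y)=0$ for $i>\delta(k)$. The right hand side of \eqref{eq-LocCoh} only involves the pieces ${\rm Gr}^F_a$ with $a\leq k$, so it vanishes for such $i$. The complex \eqref{eq-DuBois} is therefore an iterated extension of the complexes
\[ {\rm Gr}^F_{k-n}{\rm DR}(\cH^i\mathbf D^H_X)[-i],\qquad i\leq\delta(k). \]
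The graded de Rham complex of a mixed Hodge module lies in degrees $\leq 0$. Hence $\mathbb D(\underline{\Omega}^k_X)$ has cohomology only in degrees $\leq k-n+\delta(k)$, which is statement (2).

For (3), Saito's vanishing theorem \cite[Prop.~2.33]{SaitoMHM} says that $\mathbb H^s(X,{\rm Gr}^F_a{\rm DR}(M)\otimes L)=0$ for all $s>0$, all $a$ and all $M\in{\rm MHM}(X)$. It follows that
\[ \mathbb H^{s+k-n}\big(X,\mathbb D(\underline{\Omega}^k_X)\otimes L\big)=0\quad\text{for all } s>\delta(k). \]
By Grothendieck--Serre duality, this group is dual to $\mathbb H^{n-k-s}(X,\underline{\Omega}^k_X\otimes L^{-1})$.
\end{proof}

\subsection{A Barth--Lefschetz Theorem}
\begin{proof}[Proof of Corollary~\ref{cor-Barth}]
Let $I\subseteq R=\C[x_0,\dots,x_n]$ be the homogeneous ideal of $Z$, and let $e$ be the largest integer with $H^e_I(R)\neq 0$. These modules are graded, so $e$ can be computed at the homogeneous maximal ideal. Theorem~\ref{thm-Main} gives $e\leq 2(r(n+1))^{1-1/r}$.

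Put $U=\P^n\setminus Z$. Since $H^j_I(-)$ vanishes on all $R$-modules for $j>e$, coherent sheaves on $U$ have no cohomology in degrees $\geq e$. By the algebraic de Rham theorem, $H^q(U,\Q)=0$ for $q\geq n+e$. Poincar\'e duality then gives
\[ H^i(\P^n,Z;\Q)=H^i_c(U,\Q)=0\quad\text{for all } i\leq n-e. \]
Hence the restriction map is an isomorphism for $i<n-e$.
\end{proof}

\end{document}
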